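\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Density of minimal log discrepancies]{Density of minimal log discrepancies in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every rational number in $(4,n-p-5]$ is the minimal log
discrepancy of an $n$-dimensional $\mathbb{Q}$-factorial terminal singularity,
both in characteristic $p$ and in mixed characteristic $(0,p)$. For klt pairs
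with standard coefficients, the minimal log discrepancies are dense in
$[1,n-p]$. In particular, Shokurov's ACC conjecture is false in both settings,
for every prime $p$. In characteristics $2$, $3$, $5$ and $(0,2)$, density
already occurs for fourfold pairs.
\end{abstract}

\maketitle

\section{Introduction}

With the log minimal model program (LMMP) available for threefolds of residue
characteristic $p>5$ \cite{HX,Birkar,BMPSTWW,WalMFS}, attention has turned to
dimension four and beyond \cite{HW,WalCone}. Ascending chain conditions are a
principal way to make the processes that arise there stop. For example,
Waldron's cone theorem for effective fourfold pairs \cite{WalCone} rests on the
ascending chain condition (ACC) for log canonical thresholds of excellent
threefolds \cite[Theorem~1.5]{WalMFS}. The general strategy for termination of
flips is due to Shokurov \cite{Sho04}, who reduced it to two conjectures on
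minimal log discrepancies. One is lower semicontinuity \cite{Amb99}, recently
proved in characteristic zero by Landi \cite{Landi}. The other is the ACC
conjecture \cite[Problem~5]{Sho88}: the minimal log discrepancies of pairs of
fixed dimension, with coefficients in a fixed set satisfying the descending
chain condition (DCC), contain no strictly increasing sequence.

The ACC conjecture is usually stated over $\mathbb C$. It is known for surfaces
\cite{Ale93}, for toric pairs \cite{Amb06}, and for complex threefolds in the
range $[1,\infty)$ \cite{HLL}; see \cite{Ishii,Shibata} for results in positive
characteristic. In this note we show that in positive and in mixed
characteristic, minimal log discrepancies have no gaps at all over most of
their range.

Fix an algebraically closed field $k$ of characteristic $p>0$, and let $R$ be
either $k$ or its ring of Witt vectors $W(k)$.

\begin{theorem}\label{thm:terminal}
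Let $n$ be an integer and let $a$ be a rational number with
\[
 4<a\leq n-p-5.
\]
Then there are an $n$-dimensional $\mathbb{Q}$-factorial terminal variety $X$
over $R$ and a closed point $x\in X$ such that $\mld_x(X)=a$.
\end{theorem}

Allowing a boundary lowers the dimension and extends the range down to $1$.
The \emph{standard coefficients} are the numbers $1-1/m$ with
$m\in\mathbb Z_{>0}$. They form a DCC set.

\begin{theorem}\label{thm:pairs}
\leavevmode
\begin{enumerate}
\item Let $n\geq p+2$. The minimal log discrepancies at closed points of
$n$-dimensional $\mathbb{Q}$-factorial klt pairs over $R$ with standard
coefficients are dense in $[1,n-p]$.
\item Let $p\leq5$. There is a DCC set $\Gamma\subset[0,1)\cap\mathbb Q$ such
that the minimal log discrepancies at closed points of $\mathbb{Q}$-factorial
klt fourfold pairs over $k$ with coefficients in $\Gamma$ are dense in $[1,2]$.
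\end{enumerate}
\end{theorem}

The examples are explicit. For instance, let $p=2$, let
$V=W(k)[x_1]/(x_1^{2\ell}+2)$, and let $X$ be the quotient of
$\Spec V[x_2,t_1^{\pm1},t_2^{\pm1}]$ by the involution
\[
 (x_1,x_2,t_1,t_2)\longmapsto(-x_1,-x_2,t_1^{-1},t_2^{-1}).
\]
Let $S$ be the image of $\{t_2=1\}$ and let $x$ be the image of $(0,0,1,1)$.
Proposition~\ref{prop:formula} gives
\[
 \mld_x\Bigl(X,\bigl(1-\tfrac1m\bigr)S\Bigr)=\frac32+\frac{2\ell+1}{2m}
 \qquad\text{for all } \ell\geq1 \text{ and } m\geq 2\ell+1.
\]

Two related conjectures fail as well: the ACC for $a$-lc thresholds \cite{BS},
and Shokurov's conjecture that the dimension and the minimal log discrepancy
bound the Cartier index. In characteristic zero, Nakamura and Shibata have found
a non-klt counterexample to the latter \cite{NSindex}.

\begin{corollary}\label{cor:thresholds}
Let $n\geq p+2$ and let $a\in(1,n-p]$ be real. There are $n$-dimensional
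$\mathbb Q$-factorial klt germs $(x_i\in X_i,\Theta_i)$ over $R$, with
coefficients in a fixed finite set, and prime divisors $S_i\subset X_i$, such
that the thresholds
\[
 \sup\{t\mid \mld_{x_i}(X_i,\Theta_i+tS_i)\geq a\}
\]
form a strictly increasing sequence.
\end{corollary}

\begin{corollary}\label{cor:index}
For fixed $n$ and $a$ as in Theorem~\ref{thm:terminal}, the variety $X$ can be
chosen so that $K_X$ has arbitrarily large Cartier index at $x$.
\end{corollary}

\subsection{Outline of the proof}
Our singularities are quotients $X$ of toric varieties by a group scheme of
order $p$ which degenerates from $\mu_p$ to $\alpha_p$, as in \cite{TO}. In
characteristic $p$ the simplest action is given by the vector field
\[
 \delta=w\sum_{i=1}^r x_i\frac{\partial}{\partial x_i}
 +\sum_{j=1}^p z_j(w+z_j)\frac{\partial}{\partial z_j},
 \qquad w=x_1^{p\ell}.
\]
A divisor over $X$ assigns to each $x_i$ an order in $\frac1p\mathbb Z$. If
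the divisor is centered at the origin and these orders are integers, its log
discrepancy is at least $r$. Fractional orders contribute less, just as for the
cyclic quotient singularity $\frac1p(1,\dots,1)$. However, they are possible
only when the linear part of $\delta$ dominates the quadratic part, which forces
every $z_j$ to have order at least $\ell$.

We make this large order almost free by giving $\{z_p=0\}$ the coefficient
$1-1/m$. The best divisor then has log discrepancy close to a constant plus
$\ell/m$, where $\ell$ and $m$ are independent. To remove the boundary, we
replace it by a terminal toric factor whose log discrepancies are finely spaced.

Several ingredients come from earlier work. Quotients by $\mathbb Z/p$ and
$\alpha_p$ were used to construct terminal singularities that are not
Cohen--Macaulay by Yasuda \cite{Yasuda}, Totaro \cite{Totaro} and Posva
\cite{PosvaAlpha}. Totaro's examples include mixed characteristic ones, and
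Posva uses quadratic vector fields and families of such quotients. The
discrepancy formula in Lemma~\ref{lem:quotient}(1) is standard; compare
\cite{PosvaFol}. The closest precedent for the mechanism is the work of Nakamura
and Shibata \cite{NSpia,NSindex}, where divisors with fractional orders are
absent because a group acts freely on an exceptional divisor. In our examples
such divisors exist, but only at a depth that we prescribe.

\begin{remark}
We do not decide whether flips terminate. Our results show only that the ACC
conjecture is unavailable for that purpose outside characteristic zero. The
dimension of the examples grows with $p$ and their minimal log discrepancies
exceed $1$. They therefore say nothing about characteristic zero, about the
range $[0,1]$, or about the ACC for log canonical thresholds. Resolution of
singularities is not assumed anywhere.
\end{remark}

\section{Preliminaries}

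A \emph{variety} over $R$ is an integral separated scheme, flat and of finite
type over $R$. Dimension means Krull dimension, and the closed points we
consider have residue field $k$. We follow \cite{Kollar} for singularities of
pairs, except that $a(\,\cdot\,)$ denotes the \emph{log} discrepancy. A prime
divisor over a normal variety $Y$ is identified with its valuation
$v\colon K(Y)^*\to\mathbb Z$, normalized to be surjective. Thus
\[
 \mld_y(Y,B)=\inf\{a(v,Y,B)\mid v\text{ is a divisor over $Y$ with center }y\}.
\]
We write $s^+=\max(s,0)$.

\subsection{Toric pairs}
Let $V$ be either $k[x_1]$ or a discrete valuation ring which is finite and flat
over $W(k)$, with uniformizer $x_1$. For a normal toric scheme $Y$ over $V$, let
$\Sigma_Y$ be the sum of the toric boundary and the divisor $\{x_1=0\}$.

\begin{lemma}\label{lem:toric}
\leavevmode
\begin{enumerate}
\item The pair $(Y,\Sigma_Y)$ is log canonical. If $Y=Y_1\times\mathbb A^s$,
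with coordinates $u_j$ on the second factor, then so is
$(Y,\Sigma_Y+\sum_j\{u_j=-1\})$.
\item Let $Y'$ be a toric scheme over $V$ with the same function field, whose
characters are those of $Y$ multiplied by powers of $x_1$. Then
$a(v,Y,\Sigma_Y)=a(v,Y',\Sigma_{Y'})$ for every divisor $v$ which has a center
on both.
\item A monomial valuation $v$ with a center on $Y$, with integer weights and
$v(x_1)=1$, is a divisor over $Y$, and $a(v,Y,\Sigma_Y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\chi_1,\dots,\chi_d$ is a basis of characters, then
$x_1^{-1}\bigwedge_i d\log\chi_i$ generates $\omega_{Y/V}(\Sigma_Y)$. Up to sign
this form is the same for $Y'$, which proves (2). A toric resolution is smooth
over $V$, and the crepant pullbacks to it of the pairs in (1) are reduced with
simple normal crossings. So (1) follows from \cite[Corollary~2.11]{Kollar}.
For (3), divide each character $\chi$ by $x_1^{v(\chi)}$. Then $v$ is the order
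of vanishing along $\{x_1=0\}$ in the resulting torus, and (2) applies.
\end{proof}

\subsection{Quotients of degree $p$}\label{sec:quotients}
Let $Y$ be a normal $\mathbb Q$-factorial affine variety over $R$ with function
field $K$. We treat the following two situations together.
\begin{enumerate}
\item[(I)] $R=k$, and $\delta$ is a nonzero $k$-derivation of $\mathcal O_Y$
with $\delta^p\in K\delta$.
\item[(II)] $R=W(k)$, and $\delta=\sigma-1$ for an $R$-automorphism $\sigma$ of
$\mathcal O(Y)$ of order $p$.
\end{enumerate}
The \emph{fixed locus} is the zero set of $\delta(\mathcal O_Y)$. We assume that
it has codimension at least two, and in case (II) that it lies in the special
fiber.

The kernel $L$ of $\delta$ on $K$ is a subfield of index $p$. The quotient
$X=\Spec(\mathcal O(Y)\cap L)$ is a normal variety with function field $L$, and
$f\colon Y\to X$ is finite. Taking norms shows that $X$ is
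$\mathbb Q$-factorial. A divisor $v$ over $Y$ restricts on $L$ to $e\bar v$,
where $e\in\{1,p\}$ and $\bar v$ is a divisor over $X$
\cite[Lemma~2.22]{Kollar}. Every divisor over $X$ arises in this way.

Call $v$ \emph{split} if we are in case (II) and $\sigma$ does not preserve $v$.
Put $\mu=0$ if $v$ is split, and otherwise put
\[
 \mu=\min\{v(\delta g)\mid g\in\mathcal O_v\}.
\]
Thus $\mu\leq0$ unless the center of $v$ lies in the fixed locus. Finally, put
\[
 \nu=\mu\quad\text{if }e=1,\qquad\qquad \nu=\mu-1\quad\text{if }e=p.
\]

\begin{lemma}\label{lem:quotient}
Let $\Delta$ be an $\mathbb R$-divisor on $X$ and let $v$ be a divisor over $Y$.
\begin{enumerate}
\item We have $e\cdot a(\bar v,X,\Delta)=a(v,Y,f^*\Delta)-(p-1)\nu$.
\item If $v$ is not split, then $v(\delta g/g)\geq\nu$ for all $g\in K^*$.
\item If $e=p$, there is $c\in K$ with $v(c)=\nu$ such that
\[
 v\bigl(\delta g/g-v(g)\,c\bigr)>\nu\qquad\text{for all }g\in K^*.
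\]
In particular, $v(\delta g/g)>\nu$ if and only if $p$ divides $v(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is not split, then $\mathcal O_v$ is free of rank $p$ over
$\mathcal O_{\bar v}$, and $\mathcal O_v=\mathcal O_{\bar v}[t]$. Here $t$ is a
uniformizer if $e=p$, and a lift of a generator of the residue field extension
if $e=1$. Hence $\mu=v(\delta t)$.

Choose a normal proper birational model $X'\to X$ on which $\bar v$ appears.
Let $f'\colon Y'\to X'$ be its normalization in $K$. We have
\begin{equation}\label{eq:hurwitz}
 K_{Y'}\sim f'^*K_{X'}+(p-1)\sum_E\mu_EE,
\end{equation}
where $E$ runs over the prime divisors of $Y'$. In case (I), $\sum\mu_EE$ is the
divisor of the rational vector field $\delta$, and \eqref{eq:hurwitz} is the
canonical bundle formula for a purely inseparable quotient; see \cite{RS} and
\cite[Proposition~2.10]{PW}. In case (II) it is the Hurwitz formula. Indeed, the
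different is trivial at a split divisor, and at any other divisor it is
generated by $\prod_{0<i<p}(t-\sigma^it)$, each factor of which has order $\mu$.

In the same way $K_Y\sim f^*K_X$, since the fixed locus contains no divisor.
Therefore
\[
 K_{Y'/Y}-f'^*K_{X'/X}-(p-1)\sum_E\mu_EE
\]
is exceptional over $Y$ and $\mathbb Q$-linearly trivial, so it is zero. Its
coefficient at $v$ gives
\[
 a(v,Y)-1=e\bigl(a(\bar v,X)-1\bigr)+(p-1)\mu.
\]
This is (1) for $\Delta=0$. The general case follows from
$v(f^*\Delta)=e\bar v(\Delta)$.

Now suppose that $v$ is not split. Units $g$ of $\mathcal O_v$ satisfy
$v(\delta g/g)\geq\mu$. If $e=1$, then every element of $K^*$ is a unit times
an element of $L$, which gives (2). If $e=p$, put $c=\delta t/t$, so that
$v(c)=\nu$. In case (I) the map $g\mapsto\delta g/g$ is a homomorphism
$K^*\to K$, and (3) follows.

In case (II) the map $g\mapsto\sigma g/g=1+\delta g/g$ is multiplicative. As
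$e=p$, the automorphism $\sigma$ acts trivially on the residue field of $v$. So
the center of $v$ lies in the fixed locus, and the residue field has
characteristic $p$. The unit $1+c=\sigma t/t$ has norm $1$, so its residue is a
$p$-th root of unity and hence equals $1$. Thus $\nu\geq1$ and
$(1+c)^j\equiv1+jc$ modulo $t^{\nu+1}$, which again gives (3). Finally, (3)
implies (2) when $e=p$.
\end{proof}

\section{Finding divisors of small discrepancy}

The following construction produces all of our examples except the fourfolds in
characteristics $3$ and $5$.

\begin{construction}\label{con:main}
Fix integers $\ell\geq1$ and $r\geq2$. If $R=k$, put $V=k[x_1]$. If $R=W(k)$,
let $\zeta$ be a primitive $p$-th root of unity and put
\[
 V=W(k)[\zeta][x_1]/\bigl(x_1^{p\ell}-(\zeta-1)\bigr),
\]
a discrete valuation ring with uniformizer $x_1$. In both cases set
$w=x_1^{p\ell}$.

Let $N$ be a lattice, let $\tau\subset N_{\mathbb R}$ be a full-dimensional
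rational simplicial cone, and let $T$ be the corresponding affine toric scheme
over $V$. Let $\psi$ be the linear function equal to $1$ on the primitive
generators of $\tau$, and let $N^\circ$ be the set of lattice points in the
interior of $\tau$. Fix a character $y$ which is regular on $T$, and write
$\langle y,\xi\rangle$ for its pairing with $\xi\in N$. We allow $N=0$, in which
case $N^\circ=\{0\}$ and $y=1$. Put
\[
 Y_0=T\times_V\Spec V[x_2,\dots,x_r,z_1,\dots,z_p].
\]
This is a $\mathbb Q$-factorial toric scheme of dimension $\rk N+r+p$. Let $o$
be its torus-fixed point over $\{x_1=0\}$. Write
\[
 q_j=z_j\quad(j<p),\qquad q_p=yz_p,\qquad h_j=\frac{z_j}{w+q_j}.
\]
The function field $K$ is generated over $\operatorname{Frac}(V)$ by the
characters of $T$, the $x_i$ and the $h_j$.

If $R=k$, let $Y=Y_0$, and let $\delta$ be the derivation which kills the
characters of $T$ and satisfies
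\[
 \delta x_i=wx_i\quad(1\leq i\leq r),\qquad \delta z_j=z_j(w+q_j).
\]
Then $\delta w=0$ and $\delta h_j=wh_j$. Hence $(\delta/w)^p=\delta/w$, and
$\delta^p=w^{p-1}\delta$.

If $R=W(k)$, let $\sigma$ be the automorphism of $K$ which fixes $W(k)[\zeta]$
and the characters of $T$ and satisfies
\[
 \sigma x_i=\zeta x_i\quad(1\leq i\leq r),\qquad
 \sigma z_j=\frac{\zeta z_j}{1-q_j}.
\]
Then $\sigma h_j=\zeta h_j$, so $\sigma$ has order $p$. It acts on the affine
neighborhood $Y$ of $o$ obtained by inverting the functions
$1-(1+\zeta+\dots+\zeta^{i-1})q_j$ for $0<i<p$. Put $\delta=\sigma-1$.

In both cases
\begin{equation}\label{eq:action}
 \frac{\delta x_i}{x_i}=w,\qquad
 \frac{\delta z_j}{z_j}=(w+q_j)\gamma_j,
\end{equation}
where the unit $\gamma_j$ equals $1$ or $(1-q_j)^{-1}$, respectively. The fixed
locus contains $o$ and lies in $\{x_1=z_1=0\}$, so Section~\ref{sec:quotients}
applies. Let $f\colon Y\to X$ be the quotient and let $x=f(o)$. Then $o$ is the
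only point over $x$.

Finally, choose real numbers $\beta_2,\dots,\beta_r,\epsilon\in(0,1]$, and put
\[
 \beta=\sum_{i=2}^r\beta_i,\qquad
 B=\sum_{i=2}^r(1-\beta_i)\{x_i=0\}+(1-\epsilon)\{z_p=0\}.
\]
Each divisor in this sum is invariant and is not contained in the fixed locus,
so it is non-split and has $e=1$. Hence $B=f^*\Delta$ for a boundary $\Delta$ on
$X$ with the same coefficients.
\end{construction}

\begin{proposition}\label{prop:formula}
The pair $(X,\Delta)$ is $\mathbb Q$-factorial and klt. Put
\[
 M=1+\frac{\beta+\epsilon}{p}
 +\min_{\xi\in N^\circ}
 \Bigl\{\psi(\xi)+\epsilon\bigl(\ell-\langle y,\xi\rangle\bigr)^+\Bigr\}.
\]
If $M\leq1+\beta+\min_{N^\circ}\psi$, then $\mld_x(X,\Delta)=M$.
\end{proposition}

\begin{proof}
Let $v$ be a divisor over $Y$, with invariants $e$ and $\nu$, and write
$a=a(\bar v,X,\Delta)$. The characters $\chi$ of $T$ lie in $L$, so there is
$\xi\in\tau\cap N$ with $v(\chi)=e\langle\chi,\xi\rangle$ for all of them. We
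have
\begin{equation}\label{eq:nu}
 \nu\leq v(w),\qquad \nu\leq v(q_j)\quad(1\leq j\leq p).
\end{equation}
This is trivial if $\nu\leq0$, and otherwise it follows from \eqref{eq:action}
and Lemma~\ref{lem:quotient}(2).

Let $\Sigma$ be the restriction of $\Sigma_{Y_0}$ to $Y$. Since
$a(v,Y,B)=a(v,Y,\Sigma)+v(\Sigma-B)$, Lemma~\ref{lem:quotient}(1) becomes
\begin{equation}\label{eq:basic}
\begin{split}
 ea={}&a(v,Y,\Sigma)+e\psi(\xi)+v(x_1)+\sum_{i=2}^r\beta_iv(x_i)\\
 &+\sum_{j=1}^{p-1}\bigl(v(z_j)-\nu\bigr)+\epsilon v(z_p).
\end{split}
\end{equation}
Every term on the right is nonnegative, by \eqref{eq:nu} and
Lemma~\ref{lem:toric}(1). If $\nu>0$, then $v(x_1)>0$, and so $a>0$. If
$\nu\leq0$, then $ea\geq a(v,Y,B)>0$, because the toric pair $(Y,B)$ is klt.
Thus $(X,\Delta)$ is klt.

Call $v$ \emph{twisted} if $e=p$ and $\nu=v(w)$. By \eqref{eq:action},
\eqref{eq:nu} and Lemma~\ref{lem:quotient}(3),
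\begin{equation}\label{eq:untwisted}
 \text{if $v$ is not twisted, then $e$ divides $v(x_i)$ for every $i$.}
\end{equation}

We first prove the lower bound. Suppose that $v$ has center $o$. Then
$\xi\in N^\circ$, and all the $v(x_i)$ and $v(z_j)$ are positive. If $v$ is not
twisted, then \eqref{eq:basic} and \eqref{eq:untwisted} give
\[
 a\geq\psi(\xi)+1+\beta\geq M.
\]

Suppose that $v$ is twisted, and put $u_j=q_j/w$. Then $v(u_j)\geq0$ by
\eqref{eq:nu}. We claim that
\begin{equation}\label{eq:one}
 v(u_j)+v(1+u_j)\geq1\qquad(1\leq j\leq p).
\end{equation}
Indeed, $v(w)$ and $v(y)$ are divisible by $p$. So if $v(u_j)=0$, then $p$
divides $v(z_j)$, and Lemma~\ref{lem:quotient}(3) gives $v(w+q_j)>v(w)$.

The divisor $v$ has a center on the toric scheme
$T\times_V\Spec V[x_2,\dots,x_r,u_1,\dots,u_p]$. By
Lemma~\ref{lem:toric}(1) and (2),
\[
 a(v,Y,\Sigma)\geq\sum_{j=1}^pv(1+u_j).
\]
For $j<p$ we have $v(z_j)-\nu=v(u_j)$. Hence \eqref{eq:basic} and
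\eqref{eq:one} give
\[
 pa\geq p\psi(\xi)+1+\beta+(p-1)+\epsilon\bigl(v(z_p)+v(1+u_p)\bigr).
\]
The last bracket is at least $1$. Since $z_p=wu_p/y$, it is also at least
\[
 1+v(w)-v(y)\geq1+p\bigl(\ell-\langle y,\xi\rangle\bigr),
\]
again by \eqref{eq:one}. Therefore $a\geq M$ in this case as well.

It remains to attain the bound. Choose $\xi\in N^\circ$ realizing the minimum in
the definition of $M$. Let $v$ be the monomial valuation with weight $p\xi$ on
the characters of $T$ and with
\[
 v(x_i)=1,\qquad v(z_j)=1+p\ell\quad(j<p),\qquad
 v(z_p)=1+p\bigl(\ell-\langle y,\xi\rangle\bigr)^+.
\]
Its center is $o$, and $v(q_j)>v(w)$ for every $j$. We claim that
\begin{equation}\label{eq:euler}
 v\bigl(\delta g/g-v(g)\,w\bigr)>v(w)\qquad\text{for all }g\in K^*.
\end{equation}
Since $v(w)>0$, the elements satisfying this inequality form a subgroup of
$K^*$. It contains the $x_i$ and the $z_j$, by \eqref{eq:action}. It contains
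the characters of $T$ and the nonzero elements of $R$, because these are killed
by $\delta$ and have order divisible by $p$. As $\delta$ is additive, it also
contains every finite sum $\sum g_i$ of its elements for which
$v(\sum g_i)=\min v(g_i)$. Every nonzero element of $\mathcal O(Y_0)$ is such a
sum of monomials with coefficients in $R$. This proves \eqref{eq:euler}.

Applying \eqref{eq:euler} to $g\in L^*$ shows that $p$ divides $v(g)$, so
$e=p$. Since $x_1$ is a uniformizer, $\nu=v(\delta x_1/x_1)=p\ell$. By
Lemma~\ref{lem:toric}(3) we have $a(v,Y,\Sigma)=0$, and now \eqref{eq:basic}
reads $pa=pM$.
\end{proof}

\begin{lemma}\label{lem:terminal}
In Construction~\ref{con:main}, suppose that $\psi(\xi)>1$ for every nonzero
$\xi\in\tau\cap N$ other than the primitive generators of $\tau$. Then $X$ is
terminal.
\end{lemma}

\begin{proof}
We use the notation of the preceding proof with $\Delta=0$. A toric resolution
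of $T$ shows that $Y$ is terminal. Let $\bar v$ be exceptional over $X$, so that
$v$ is exceptional over $Y$. If $\mu\leq0$, then Lemma~\ref{lem:quotient}(1)
gives $ea\geq a(v,Y)+e-1>e$.

Otherwise the center of $v$ lies in the fixed locus. By \eqref{eq:action} we
then have $v(x_1)>0$, and also $v(y)>0$ or $v(z_p)>0$. If $v(y)>0$, then
$\psi(\xi)\geq1$, and \eqref{eq:basic} gives $a>1$. If $v(y)=0$, then
\eqref{eq:basic} gives $ea\geq v(x_1)+v(z_p)$, and both terms are positive. One
of them is at least $e$. This follows from \eqref{eq:untwisted} if $v$ is not
twisted, and from $v(z_p)=v(q_p)\geq v(w)\geq p$ if it is. So again $a>1$.
\end{proof}

In characteristics $3$ and $5$, the $p$ variables $z_j$ can be replaced by two
variables of total weight $p$. We use the classical vector fields whose
quotients are rational double points of types $E_6$ and $E_8$.

\begin{proposition}\label{prop:fourfolds}
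Let $p\in\{3,5\}$, let $\ell\geq1$ be an integer, and let
$\beta,\epsilon\in(0,1]$. Suppose that
\[
 M:=1+\frac{\beta+\epsilon}{p}+\epsilon\ell\leq1+\beta.
\]
Then there are a $\mathbb Q$-factorial klt fourfold pair $(X,\Delta)$ over $k$,
with coefficients $1-\beta$ and $\frac{2(1-\epsilon)}{p(p-1)}$, and a closed
point $x\in X$ such that $\mld_x(X,\Delta)=M$.
\end{proposition}

\begin{proof}
Put $(\lambda_1,\lambda_2,b)=(1,2,3)$ if $p=3$, and
$(\lambda_1,\lambda_2,b)=(2,3,2)$ if $p=5$. Then
\[
 \lambda_1+\lambda_2=p,\qquad\lambda_2=\lambda_1+1,\qquad (b-1)\lambda_1=2.
\]
On $Y=\Spec k[x_1,x_2,z_1,z_2]$, put $w=x_1^{p\ell}$ and define a derivation by
\[
 \delta x_i=wx_i,\qquad \delta z_1=\lambda_1wz_1+z_2,\qquad
 \delta z_2=\lambda_2wz_2+z_1^b.
\]
Let $u_j=z_j/w^{\lambda_j}$ and $Y'=\Spec k[x_1,x_2,u_1,u_2]$. On $Y'$ we have
$\theta:=\delta/w=H+D$, where $H$ is the Euler field with weights
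$(1,1,\lambda_1,\lambda_2)$ and
\[
 D=u_2\frac{\partial}{\partial u_1}+u_1^b\frac{\partial}{\partial u_2}.
\]
For $p=3$ we find $D^3u_1=3u_1^2u_2=0$, and for $p=5$ we find
$D^5u_1=10u_1^2u_2=0$. As $u_2=Du_1$, it follows that $D^p=0$. Since $H^p=H$ and
$[H,D]=D$, Jacobson's formula gives $\theta^p=\theta$. The fixed locus of
$\delta$ is the line $\{x_1=z_1=z_2=0\}$, so Section~\ref{sec:quotients}
applies. Let $f\colon Y\to X$ be the quotient and let $x$ be the image of the
origin.

Put $\gamma=(1-\epsilon)/\lambda_1$ and
$B=(1-\beta)\{x_2=0\}+\gamma\{z_1=0\}$. The first of these divisors is invariant
and has $e=1$, while the second is not invariant and has $e=p$. So $B=f^*\Delta$
for a boundary $\Delta$ with coefficients $1-\beta$ and $\gamma/p$, as stated.

Let $v$ be a divisor over $Y$ and write $a=a(\bar v,X,\Delta)$. By
Lemma~\ref{lem:quotient}(2) we have $\nu\leq v(w)$ and
\begin{equation}\label{eq:weights}
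 v(z_2)\geq\nu+v(z_1),\qquad b\,v(z_1)\geq\nu+v(z_2).
\end{equation}
These inequalities imply $v(z_j)\geq\lambda_j\nu$. Also
\[
 a(v,Y,B)\geq v(x_1)+\beta v(x_2)+(1-\gamma)v(z_1)+v(z_2).
\]
Hence Lemma~\ref{lem:quotient}(1) gives
\[
 ea\geq v(x_1)+\beta v(x_2)+\epsilon\nu^+.
\]
If $\nu\leq0$ we also have $ea\geq a(v,Y,B)>0$, so $(X,\Delta)$ is klt.

Now let $v$ be centered at the origin. Unless $e=p$ and $\nu=v(w)$, both
$v(x_i)$ are divisible by $e$, as in \eqref{eq:untwisted}, and then
$a\geq1+\beta\geq M$. So assume that $e=p$ and $\nu=v(w)$. Then $v$ has a center
on $Y'$. Put
\[
 \alpha=a(v,Y')-v(x_1)-v(x_2).
\]
The Jacobian of $Y'\to Y$ is $w^p$, so Lemma~\ref{lem:quotient}(1) becomes
\begin{equation}\label{eq:fourfold}
 pa=v(x_1)+\beta v(x_2)+\epsilon v(w)+\alpha-\gamma v(u_1).
\end{equation}
To obtain $a\geq M$, it is therefore enough to prove that
\begin{equation}\label{eq:alpha}
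 \alpha-\gamma v(u_1)\geq p-\gamma\lambda_1.
\end{equation}

Since $\mu>v(w)$, the center of $v$ on $\Spec k[u_1,u_2]$ is one of the finitely
many zeros $P$ of $\theta$. The operator $\theta$ is diagonalizable and
preserves the ideal of $P$, so there are local coordinates $g_1,g_2$ at $P$
which are eigenvectors. The sum of their eigenvalues is the trace of the linear
part of $\theta$ at $P$, namely $\lambda_1+\lambda_2=0\in k$. Thus
$\delta(g_1g_2)=0$, and so $p$ divides $v(g_1g_2)$. It follows that
\[
 \alpha\geq v(g_1)+v(g_2)\geq p.
\]
This proves \eqref{eq:alpha} if $v(u_1)\leq\lambda_1$. Otherwise
\eqref{eq:weights} gives $v(u_2)\geq v(u_1)\geq\lambda_1+1$. Then
$\alpha\geq v(u_1)+v(u_2)\geq2v(u_1)$, and
\[
 \alpha-\gamma v(u_1)\geq(2-\gamma)(\lambda_1+1)
 =p+1-\gamma\lambda_1-\gamma\geq p-\gamma\lambda_1.
\]

Finally, take $P=(0,0)$, where the eigenvalues are $\lambda_1$ and $\lambda_2$.
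Let $v$ be the monomial valuation with weights $(1,1,\lambda_1,\lambda_2)$ in
the coordinates $(x_1,x_2,g_1,g_2)$. Its center on $Y$ is the origin. In the
completed local ring of $Y'$, the derivation $\theta$ multiplies each monomial
by its weight. So every nonzero polynomial on $Y'$ killed by $\theta$ has order
divisible by $p$. Every element of $L^*$ is a quotient of two such polynomials,
so $e=p$, and $\nu=v(\delta x_1/x_1)=v(w)$. We have $\alpha=p$ and
$v(u_1)\geq\lambda_1$, so \eqref{eq:fourfold} gives $a\leq M$.
\end{proof}

\section{Proof of the density theorems}

\begin{proof}[Proof of Theorem~\ref{thm:terminal}]
Since $a>4\geq2+4/p$, we can write
\[
 a=2+\frac4p+s+\rho,\qquad s\in\mathbb Z_{\geq0},\quad
 \rho\in(0,1]\cap\mathbb Q.
\]
The bound $a\leq n-p-5$ gives $s\leq n-p-8$, so $d:=n-p-4-s$ is at least $4$.
Choose positive integers $\ell$ and $m$ with
\begin{equation}\label{eq:ratio}
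 \frac{(d-2)\ell}{m}=\rho.
\end{equation}
In particular $\ell<m$. Let
\[
 N=\Bigl(\mathbb Z^d+\mathbb Z\cdot\tfrac1m(1,\dots,1,-1)\Bigr)\oplus\mathbb Z^s,
\]
and let $\tau$ be the positive orthant. Its primitive generators are the
standard basis vectors, so $\psi$ is the sum of the coordinates. Let $y$ be the
character with $\langle y,\xi\rangle=m\xi_1$. Apply Construction~\ref{con:main}
with $r=4$ and $\beta_2=\beta_3=\beta_4=\epsilon=1$. Then $\Delta=0$, and $X$
has dimension $d+s+4+p=n$.

If $\xi\in\tau\cap N$ is not integral, then $\xi_1,\dots,\xi_d$ are all positive
and $\xi_2+\xi_d$ is an integer, so $\psi(\xi)>1$. Hence $X$ is terminal by
Lemma~\ref{lem:terminal}. In the same way, every $\xi\in N^\circ$ satisfies
\begin{equation}\label{eq:psi}
 \psi(\xi)\geq\xi_1+1+s>1+s.
\end{equation}

We claim that
\[
 \min_{\xi\in N^\circ}\bigl\{\psi(\xi)+(\ell-m\xi_1)^+\bigr\}=1+s+\rho.
\]
If $m\xi_1<\ell$ or $\xi_1\geq1$, then the expression is at least $2+s$, by
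\eqref{eq:psi}. Otherwise $\xi_1=j/m$ with $\ell\leq j<m$, and
\[
 \psi(\xi)\geq(d-1)\frac jm+\Bigl(1-\frac jm\Bigr)+s\geq1+s+\rho.
\]
Equality holds at
$\xi=(\frac\ell m,\dots,\frac\ell m,1-\frac\ell m;1,\dots,1)$, which proves the
claim.

Since $\beta=3$, the number $M$ of Proposition~\ref{prop:formula} is
\[
 M=1+\frac4p+(1+s+\rho)=a.
\]
Moreover $M\leq5+s<1+\beta+\min_{N^\circ}\psi$, by \eqref{eq:psi}. Therefore
$\mld_x(X)=a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
For (1), let $b,\ell,m$ be positive integers. Apply Construction~\ref{con:main}
with $N=0$, $r=n-p$, $\beta_i=1/b$ and $\epsilon=1/m$. The pair $(X,\Delta)$ has
dimension $n$ and standard coefficients, and $\beta=(r-1)/b$. By
Proposition~\ref{prop:formula},
\begin{equation}\label{eq:dense}
 \mld_x(X,\Delta)=1+\frac\beta p+\epsilon\Bigl(\ell+\frac1p\Bigr)
\end{equation}
whenever the right-hand side is at most $1+\beta$. The numbers $(\ell+1/p)/m$
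are dense in $\mathbb R_{>0}$, so these values are dense in the interval
\[
 I_b=\Bigl(1+\frac{r-1}{pb},\ 1+\frac{r-1}{b}\Bigr].
\]
Since $pb\geq b+1$, the intervals $I_b$ cover $(1,r]$. This proves (1).

For $p=2$, statement (2) is the case $n=4$ of (1). For $p\in\{3,5\}$, apply
Proposition~\ref{prop:fourfolds} with $\beta=1/b$ and $\epsilon=1/m$. It gives
the same formula \eqref{eq:dense}, with coefficients in the DCC set
\[
 \Gamma=\Bigl\{1-\frac1m\Bigm| m\geq1\Bigr\}\cup
 \Bigl\{\frac{2}{p(p-1)}\Bigl(1-\frac1m\Bigr)\Bigm| m\geq1\Bigr\}.
\]
The preceding argument with $r=2$ now applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thresholds}]
In the notation of the preceding proof, fix $b$ with $a\in I_b$. Write
$\Delta=\Theta+(1-\epsilon)S$, where $S$ is the image of $\{z_p=0\}$ and the
coefficients of $\Theta$ equal $1-1/b$. For $\ell\gg0$ the number
\[
 \epsilon_\ell=\frac{a-1-\beta/p}{\ell+1/p}
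\]
lies in $(0,1]$, and \eqref{eq:dense} holds for every real
$\epsilon\in(0,\epsilon_\ell]$. Thus the minimal log discrepancy equals $a$ for
$\epsilon=\epsilon_\ell$ and is smaller for $\epsilon<\epsilon_\ell$. The
threshold is therefore $1-\epsilon_\ell$, which increases strictly with $\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
In the proof of Theorem~\ref{thm:terminal} we have $K_Y\sim f^*K_X$. So the
index of $K_X$ at $x$ is a multiple of the index of $K_Y$ at $o$, which is
$m/\gcd(m,d-2)$. Multiplying $\ell$ and $m$ by a common factor preserves
\eqref{eq:ratio} and makes this index arbitrarily large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale93}
V.~Alexeev, \emph{Two two-dimensional terminations}, Duke Math. J. \textbf{69}
(1993), 527--545.

\bibitem{Amb99}
F.~Ambro, \emph{On minimal log discrepancies}, Math. Res. Lett. \textbf{6}
(1999), 573--580.

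\bibitem{Amb06}
F.~Ambro, \emph{The set of toric minimal log discrepancies}, Cent. Eur. J. Math.
\textbf{4} (2006), 358--370.

\bibitem{BMPSTWW}
B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron and
J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program
for threefolds in mixed characteristic}, arXiv:2012.15801.

\bibitem{Birkar}
C.~Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 169--212.

\bibitem{BS}
C.~Birkar and V.~V.~Shokurov, \emph{Mld's vs thresholds and flips}, J. Reine
Angew. Math. \textbf{638} (2010), 209--234.

\bibitem{HW}
C.~Hacon and J.~Witaszek, \emph{On the relative minimal model program for
fourfolds in positive and mixed characteristic}, Forum Math. Pi \textbf{11}
(2023).

\bibitem{HX}
C.~Hacon and C.~Xu, \emph{On the three dimensional minimal model program in
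positive characteristic}, J. Amer. Math. Soc. \textbf{28} (2015), 711--744.

\bibitem{HLL}
J.~Han, J.~Liu and Y.~Luo, \emph{ACC for minimal log discrepancies of terminal
threefolds}, arXiv:2202.05287.

\bibitem{Ishii}
S.~Ishii, \emph{The minimal log discrepancies on a smooth surface in positive
characteristic}, arXiv:1905.12792.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts
in Mathematics 200, Cambridge University Press, 2013.

\bibitem{Landi}
A.~Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded},
arXiv:2611.30971.

\bibitem{NSpia}
Y.~Nakamura and K.~Shibata, \emph{A counterexample to the PIA conjecture for
minimal log discrepancies}, preprint, 2024.

\bibitem{NSindex}
Y.~Nakamura and K.~Shibata, \emph{A non-klt counterexample to Shokurov's index
conjecture}, arXiv:2608.28038.

\bibitem{PW}
Z.~Patakfalvi and J.~Waldron, \emph{Singularities of general fibers and the
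LMMP}, Amer. J. Math. \textbf{144} (2022), 505--540.

\bibitem{PosvaFol}
Q.~Posva, \emph{On the singularities of quotients by 1-foliations},
arXiv:2311.16694.

\bibitem{PosvaAlpha}
Q.~Posva, \emph{Pathological MMP singularities as $\alpha_p$-quotients},
arXiv:2501.01179.

\bibitem{RS}
A.~N.~Rudakov and I.~R.~Shafarevich, \emph{Inseparable morphisms of algebraic
surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976), 1269--1307.

\bibitem{Shibata}
K.~Shibata, \emph{Minimal log discrepancies in positive characteristic},
arXiv:1912.04665.

\bibitem{Sho88}
V.~V.~Shokurov, \emph{Problems about Fano varieties}, in Birational geometry of
algebraic varieties: open problems, Katata, 1988, 30--32.

\bibitem{Sho04}
V.~V.~Shokurov, \emph{Letters of a bi-rationalist V. Minimal log discrepancies
and termination of log flips}, Proc. Steklov Inst. Math. \textbf{246} (2004),
315--336.

\bibitem{TO}
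J.~Tate and F.~Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ec. Norm.
Sup\'er. \textbf{3} (1970), 1--21.

\bibitem{Totaro}
B.~Totaro, \emph{Terminal 3-folds that are not Cohen--Macaulay},
arXiv:2407.02608.

\bibitem{WalMFS}
J.~Waldron, \emph{Mori fibre spaces for $3$-folds over imperfect fields},
arXiv:2303.00615.

\bibitem{WalCone}
J.~Waldron, \emph{The cone theorem for effective fourfold pairs in
characteristic $p>5$}, arXiv:2608.14236.

\bibitem{Yasuda}
T.~Yasuda, \emph{Discrepancies of $p$-cyclic quotient varieties},
arXiv:1710.06044.

\end{thebibliography}

\end{document}
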